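\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{Remark}[equation]{Remark}

\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}

\begin{document}
\title[Rational points and finite presentability]{Rational points and finite presentability of soluble linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Finitely presented metabelian groups were characterized by Bieri and Strebel, and finitely presented soluble $S$-arithmetic groups by Abels. For a general nilpotent-by-abelian group their work provides two necessary conditions, one on the first and one on the second homology of the nilpotent part. We show that these conditions are not sufficient, and that they cannot be replaced by any effective criterion. To a projective variety over $\bQ$ or $\bF_p(s)$ we attach a finitely generated group of triangular matrices which satisfies both conditions, and which is finitely presented exactly when the variety has a rational point. It follows that finite presentability of soluble linear groups is undecidable.
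\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $G$ be a finitely generated group with a nilpotent normal subgroup $N$ such that $Q = G/N$ is abelian. By the Lie-Kolchin-Mal'cev theorem, every finitely generated soluble linear group has a subgroup of finite index of this form. A basic problem about such groups is to recognize which of them are finitely presented. For abelian $N$ it was posed by Baumslag \cite{Bau74} and solved by Bieri and Strebel \cite{BS80}: $G$ is finitely presented if and only if $N$ is a tame $\bZ Q$-module.

For arbitrary nilpotent $N$, finite presentability of $G$ has the following two consequences.
\begin{enumerate}
\item[(T)] The $\bZ Q$-module $N/[N,N]$ is tame. Equivalently, $G/[N,N]$ is finitely presented.
\item[(H)] The $\bZ Q$-module $H_2(N;\bZ)$ is finitely generated.
\end{enumerate}
Abels \cite{Abe87} proved that for soluble $S$-arithmetic groups over number fields, two conditions of this form are also sufficient. These groups have finite rank, and much less is known in infinite rank. Sufficient conditions for certain groups were found by Groves \cite{Gro91}, and we refer to \cite{Str84} for a survey of the problem. To our knowledge it has remained open whether (T) and (H) imply finite presentability, and more broadly whether the criteria of Bieri-Strebel and Abels have any extension to all soluble linear groups.

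We show that the obstacle to such an extension is arithmetic.

\begin{Theorem}\label{thm:main}
Let $k$ be $\bQ$ or $\bF_p(s)$, and let $Z$ be a nonempty projective scheme over $k$. From equations for $Z$ one can compute finitely many upper triangular matrices over $k(t_1,t_2,t_3)$ which generate a group $G_Z = N \rtimes Q$ with the following properties.
\begin{enumerate}
\item $N$ is nilpotent of class two, $Q$ is free abelian, and conditions \textup{(T)} and \textup{(H)} hold.
\item If $Z(k) \neq \varnothing$, then $G_Z$ is finitely presented.
\item If $Z(k) = \varnothing$, then $G_Z$ is not finitely presented. In fact, every finitely presented group which maps onto $G_Z$ contains a nonabelian free group.
\end{enumerate}
\end{Theorem}

For example, the conic $x^2+y^2+z^2=0$ over $\bQ$ yields a soluble subgroup of some $\GL_n(\bR)$ which satisfies (T) and (H) but is not finitely presented. By \cite{BS80}, two is the smallest nilpotency class for which this can happen. Letting $Z$ vary, we obtain the following.

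\begin{Theorem}\label{thm:undec}
Let $p$ be an odd prime. No algorithm decides, given a finite set of invertible upper triangular matrices over $\bF_p(s,t_1,t_2,t_3)$, whether the group they generate is finitely presented. This remains true if the group is promised to be as in Theorem \ref{thm:main}(1).
\end{Theorem}

In characteristic zero our conclusion is a reduction rather than an undecidability statement: an algorithm for triangular matrices over $\bQ(t_1,t_2,t_3)$ would decide the existence of rational points on projective varieties over $\bQ$.

For linear groups in general, undecidability of finite presentability follows from the work of Mihailova \cite{Mih58} and Grunewald \cite{Gru78} on fiber products of free groups. That construction depends on free subgroups. Among soluble groups, Kharlampovich \cite{Kha81} found a finitely presented group with unsolvable word problem, but such a group cannot be linear. The groups $G_Z$, being linear, are residually finite and have solvable word problem.

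The construction combines two known tools. One is the device of Baumslag \cite{Bau72} and Remeslennikov \cite{Rem73} for deducing infinitely many commutation relations from finitely many, which is also central to \cite{Kha81}. The other is the theory of nonpositively curved triangles of groups, due to Gersten and Stallings \cite{Sta91}. We build $N$ from three Heisenberg groups, all defined by one bilinear map $b$. In the spirit of \cite{Abe87}, we then compare $N$ with the amalgam of these subgroups. Related amalgams appear among the Kac-Moody-Steinberg groups of \cite{EJ10}. Condition (H) depends only on the behavior of $b$ over algebraically closed fields. The curvature of the triangle, on the other hand, depends on whether $b(x,y)=0$ has a nontrivial rational solution.

Section \ref{sec:gen} recalls the results we quote. In Section \ref{sec:bilinear} we attach a group to a bilinear map, and give criteria for it to be finitely presented, to fail to be so, and to satisfy (H) (Propositions \ref{prop:split}, \ref{prop:aniso}, and \ref{prop:homology}). In Section \ref{sec:main} we encode a projective scheme in a bilinear map (Proposition \ref{prop:encode}) and deduce the two theorems.

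\section{Generalities}\label{sec:gen}

\subsection{Conventions}
Rings are commutative and unital, and $[g,h] = ghg^{-1}h^{-1}$. We use two standard facts. First, a surjection from a finitely generated group to a finitely presented group has a kernel which is the normal closure of a finite set. Second, if $H$ is finitely presented and $Q = H/L$ is abelian, then $H_2(L;\bZ)$ is a finitely generated $\bZ Q$-module. Indeed, it is a quotient of the second homology of the $Q$-cover of a finite presentation complex, and $\bZ Q$ is Noetherian.

\subsection{Tame modules}
Let $P$ be a finitely generated abelian group and $X$ a finitely generated $\bZ P$-module. For a homomorphism $\chi: P \to \bR$ we set $P_\chi = \chi^{-1}[0,\infty)$. The module $X$ is tame if, for each $\chi \neq 0$, it is finitely generated over $\bZ P_\chi$ or over $\bZ P_{-\chi}$. It is finitely generated over $\bZ P_\chi$ whenever some element of $\bZ P$ supported in $\chi^{-1}(0,\infty)$ acts on it as the identity \cite[Prop. 2.1]{BS80}. The main theorem of \cite{BS80} states that an extension of $X$ by $P$ is finitely presented if and only if $X$ is tame.

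By an admissible ring we mean a ring $A$ with chosen elements $u_1, \dotsc, u_r$ such that all $u_j$ and $1+u_j$ are units, and such that these units and their inverses generate $A$. Its group of monomials is the free abelian group $P$ on symbols $m_1, m'_1, \dotsc, m_r, m'_r$. Sending $m_j \mapsto u_j$ and $m'_j \mapsto 1+u_j$ defines a surjection $\bZ P \to A$. We will use the Baumslag-Remeslennikov device in the following form.

\begin{Proposition}\label{prop:baumslag}
Let $X$ be a finitely generated module over an admissible ring with group of monomials $P$. Then $X \rtimes P$ is finitely presented. Moreover, there is a finite subset $S \subset X$ with the following property. If $P$ acts on a group $H$, and $\iota, \iota': X \to H$ are equivariant homomorphisms such that $\iota(S)$ commutes with $\iota'(S)$, then $\iota(X)$ commutes with $\iota'(X)$.
\end{Proposition}
\begin{proof}
Given $\chi \neq 0$, choose $j$ so that $0$, $\chi(m_j)$, $\chi(m'_j)$ are not all equal. After possibly replacing $\chi$ with $-\chi$, the minimum of these three numbers is attained exactly once. The element $1 + m_j - m'_j$ annihilates $X$. Dividing it by its term of minimal value, we obtain an element supported in $\chi^{-1}(0,\infty)$ which acts as the identity. Thus $X$ is tame and $X \rtimes P$ is finitely presented.

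The same applies to $X \oplus X$, so the kernel of $(X * X) \rtimes P \to (X \oplus X) \rtimes P$ is the normal closure of a finite set. It is also the normal closure of the commutators between the two free factors. Finitely many of these commutators therefore suffice, and we let $S$ consist of their entries.
\end{proof}

\subsection{Triangles of groups}\label{sec:triangles}
From now on, indices $i$ are taken modulo $3$. Suppose we are given groups $X_i$ and $N_i$, together with embeddings of $X_{i+1}$ and $X_{i+2}$ in $N_i$. Let $\Lambda$ be the colimit of this diagram. Let $\Gamma_i$ be the bipartite graph with vertex set $N_i/X_{i+1} \sqcup N_i/X_{i+2}$, in which each $g \in N_i$ gives an edge joining $gX_{i+1}$ to $gX_{i+2}$.

Assume no $\Gamma_i$ has a cycle of length less than $6$. Then by \cite{Sta91}, \cite[Thm. II.12.28]{BH99}, the groups $N_i$ embed in $\Lambda$, and $\Lambda$ acts on a CAT(0) complex of equilateral Euclidean triangles. A triangle with vertices $o_1,o_2,o_3$ is a strict fundamental domain. The stabilizer of $o_i$ is $N_i$, the stabilizer of the opposite side is $X_i$, and the link of $o_i$ is $\Gamma_i$ with edges of length $\pi/3$.

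An edge path in this complex is a local geodesic if, at each of its interior vertices, the two adjacent edges are at distance at least $\pi$ in the link. In a CAT(0) space local geodesics are geodesics \cite[Prop. II.1.4]{BH99}, so such a path is embedded.

\subsection{Rational points}
Pheidas \cite{Phe91} proved that for odd $p$ no algorithm decides whether a system of polynomial equations over $\bF_p(s)$ has a solution in $\bF_p(s)$. We need the same statement for projective schemes. Reductions from the affine to the projective problem are known, see \cite{Poo09}. We include a short one, modeled on an argument of R. M. Robinson over $\bQ$.

\begin{Proposition}\label{prop:projective}
Let $k = \bF_p(s)$ with $p$ odd. No algorithm decides whether a projective scheme over $k$, given by homogeneous equations, has a $k$-point.
\end{Proposition}
\begin{proof}
Fix a nonsquare $\epsilon \in \bF_p$ and set $\rho(w) = -\epsilon w_1^2 - s w_2^2 + \epsilon s w_3^2$. The form
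$$ a^2 + \rho(w) = (a^2 - \epsilon w_1^2) - s(w_2^2 - \epsilon w_3^2) $$
has no nontrivial zero over $k$. This is because each parenthesis vanishes only when its variables do, and otherwise has even order at $s=0$. Let $Y \subset \bP^1 \times \bP^1 \times \bP^4$, with coordinates $(x_0:x_1)$, $(u:v)$, and $(a:h:w_1:w_2:w_3)$, be defined by
$$ a^2 + \rho(w) + \epsilon h^2 = 0, \qquad a\, x_0\, v^2 = h\, x_1 \big(u^2 - (1+s^2)v^2\big). $$
We claim that the image of $Y(k)$ in the first factor is $\{x_0 \neq 0\}$.

At a $k$-point the first equation forces $h \neq 0$. Since $1+s^2$ is not a square in $k$, the second then forces $x_0 \neq 0$.

Conversely, let $x_1 \in k$ and put $x_0 = v = h = 1$. The element $1+s^2$ is a square in the completions of $k$ at $0$ and $\infty$. By weak approximation we can choose $u$ so that $a := x_1(u^2 - 1 - s^2)$ vanishes at both of these places. There $a^2 + \epsilon$ is $\epsilon$ times a nonzero square, so the form $\rho(w) + (a^2+\epsilon)w_0^2$ is isotropic. At every other place $\rho$ is a ternary form with unit coefficients, hence is already isotropic. The Hasse-Minkowski theorem \cite[66:1]{OMe63} now provides a nontrivial zero over $k$. It has $w_0 \neq 0$, since $\rho$ has no nontrivial zero over $k$. This proves the claim.

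Given a polynomial system in $n$ variables, homogenize it in each variable separately and pull it back along $Y^n \to (\bP^1)^n$. By the claim, the resulting scheme has a $k$-point if and only if the system has a solution. A Segre embedding gives homogeneous equations for it, so the proposition follows from \cite{Phe91}.
\end{proof}

\section{Groups attached to bilinear maps}\label{sec:bilinear}

In this section $R$ is an admissible ring, $V$ and $W$ are nonzero free $R$-modules of finite rank, and $b: V \times V \to W$ is a bilinear map whose values span $W$. Undecorated tensor products are over $R$. We will be interested in two opposite situations.

We say $b$ is \emph{nonsingular} if $b(v,v') = 0$ implies $v = 0$ or $v' = 0$. We say $b$ is \emph{split} if $V$ is spanned by vectors $v$ for which the set
\begin{equation}\label{eq:split}
\{\, b(v',v'') \mid b(v,v') = 0 \text{ and } b(v'',v) = 0 \,\}
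\end{equation}
spans $W$.

Given an $R$-module $M$, let $X_1,X_2,X_3$ be copies of $V \otimes M$ and let $Y_1,Y_2,Y_3$ be copies of $W \otimes M \otimes M$. We extend $b$ to maps $X_{i+1} \times X_{i+2} \to Y_i$ by $b(v \otimes m, v' \otimes m') = b(v,v') \otimes m \otimes m'$. Let $N(M)$ be the set $\prod X_i \times \prod Y_i$ with multiplication
\begin{equation}\label{eq:law}
(x_i,y_i)_i \cdot (x'_i,y'_i)_i = \big(x_i + x'_i,\ y_i + y'_i + b(x_{i+1},x'_{i+2})\big)_i.
\end{equation}
This is a nilpotent group in which the $Y_i$ are central, and in which $[x,x'] = b(x,x') \in Y_i$ for $x \in X_{i+1}$ and $x' \in X_{i+2}$. Its commutator subgroup is $\prod Y_i$.

Let $N_i(M) = X_{i+1}X_{i+2}Y_i$ be the subgroup generated by $X_{i+1}$ and $X_{i+2}$. These subgroups form a triangle as in Section \ref{sec:triangles}, and we write $\Lambda(M)$ for its colimit. We have an exact sequence
$$ 1 \to K(M) \to \Lambda(M) \to N(M) \to 1. $$
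It is functorial in triples $(\phi_1,\phi_2,\phi_3)$ of $R$-linear maps $M \to M'$, which act by $1 \otimes \phi_i$ on $X_i$ and by $1 \otimes \phi_{i+1} \otimes \phi_{i+2}$ on $Y_i$.

\begin{Lemma}\label{lem:kernel}
The group $K(M)$ is the normal closure in $\Lambda(M)$ of the commutators
\begin{equation}\label{eq:relator}
[\, w \otimes a_{i+1} \otimes a_{i+2},\ v \otimes a_i \,] \in [Y_i,X_i],
\end{equation}
where $i \in \{1,2,3\}$, $v \in V$, $w \in W$, and $a_1,a_2,a_3 \in M$.
\end{Lemma}
\begin{proof}
These elements lie in $K(M)$. Modulo their normal closure, each $Y_i$ commutes with $X_1$, $X_2$, and $X_3$, hence is central. Every element of the quotient can then be written as $x_1x_2x_3y_1y_2y_3$ with $x_i \in X_i$ and $y_i \in Y_i$. Distinct such expressions have distinct images in $N(M)$.
\end{proof}

We now specialize to $M = A := R[t,t^{-1},(1+t)^{-1}]$. We make $A$ admissible by adding $t$ to the chosen elements of $R$, and write $P$ for its group of monomials. Let $\nu: P \to \bZ$ be the exponent of the symbol corresponding to $t$. Expanding in Laurent series embeds $A$ in $R(\!(t)\!)$, and the image of $q \in P$ lies in $t^{\nu(q)}R[[t]]$. Since $P$ acts on $A$ by multiplication, $P^3$ acts on $N(A)$ and $\Lambda(A)$. We set
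$$ Q = \{ (q_1,q_2,q_3) \in P^3 \mid \nu(q_1) + \nu(q_2) + \nu(q_3) = 0 \}, $$
$$ G(b) = N(A) \rtimes Q, \qquad \wh{G}(b) = \Lambda(A) \rtimes Q. $$
Thus $G(b) = \wh{G}(b)/K(A)$. The projection of $Q$ to any two factors of $P^3$ is surjective, so all $X_i$ and $Y_i$ are finitely generated $\bZ Q$-modules.

\begin{Proposition}\label{prop:cover}
The group $\wh{G}(b)$ is finitely presented.
\end{Proposition}
\begin{proof}
Fix $i$. Write $X = X_{i+1}$ and $X' = X_{i+2}$, and write $P$ and $P'$ for the corresponding factors of $P^3$. We first show that $N_i(A) \rtimes (P \times P')$ is finitely presented.

The group $(X * X') \rtimes (P \times P')$ is obtained from $(X \rtimes P) * (X' \rtimes P')$ by making $P$ commute with the second free factor and $P'$ with the first. It is therefore finitely presented, by Proposition \ref{prop:baumslag}. Let $E \subset X$ and $E' \subset X'$ be finite sets of module generators, and let $S \subset X$ and $S' \subset X'$ be the finite sets given by that proposition. Impose the finitely many relations stating that $S$ commutes with $e'Se'^{-1}$ for $e' \in E'$, and that $S'$ commutes with $eS'e^{-1}$ for $e \in E$. The result is a finitely presented group $D \rtimes (P \times P')$, where $D$ is a quotient of $X * X'$. The new relations hold in $N_i(A)$, so we have an equivariant surjection $D \to N_i(A)$.

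As $P$ fixes $e' \in E'$, the natural map $X \to D$ and its conjugate by $e'$ are both $P$-equivariant. By Proposition \ref{prop:baumslag}, $X$ commutes with $e'Xe'^{-1}$ in $D$. Applying $P'$, which fixes $X$, we see this holds for all $e'$ in the orbit $P'E'$. Symmetrically, $X'$ commutes with $eX'e^{-1}$ for all $e \in PE$. For such $e$ and $e'$, the element
$$ [e,e'] = e \cdot (e'e^{-1}e'^{-1}) = (ee'e^{-1}) \cdot e'^{-1} $$
thus commutes with both $X$ and $X'$, and so is central in $D$.

The sets $PE$ and $P'E'$ generate $X$ and $X'$ as groups, so these central elements generate $[D,D]$. They form finitely many orbits under $P \times P'$. Hence $[D,D]$ is a finitely generated module over the Noetherian ring $\bZ[P \times P']$. The kernel of $D \to N_i(A)$ is a submodule of $[D,D]$, because the abelianization of $N_i(A)$ is $X \oplus X'$. This kernel is therefore finitely generated as a module, and $N_i(A) \rtimes (P \times P')$ is finitely presented.

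The surjection $Q \to P \times P'$ splits, and its kernel acts trivially on $N_i(A)$. So $N_i(A) \rtimes Q$ is the product of the preceding group with a free abelian group of finite rank, and is also finitely presented. Finally, $\wh{G}(b)$ is obtained from the free product of the three groups $N_i(A) \rtimes Q$ by identifying, for each $j$, the two copies of the finitely generated group $X_j \rtimes Q$.
\end{proof}

Finite presentability of $G(b)$ is thus a question about $K(A)$. In the split case this kernel is trivial.

\begin{Proposition}\label{prop:split}
If $b$ is split, then $G(b) = \wh{G}(b)$. In particular, $G(b)$ is finitely presented.
\end{Proposition}
\begin{proof}
Let $v$ be a vector for which (\ref{eq:split}) spans $W$, and let $x = v \otimes a \in X_i$. Suppose that $b(v,v') = b(v'',v) = 0$. Then $x$ commutes with $v' \otimes a' \in X_{i+1}$ inside $N_{i+2}(A)$, and with $v'' \otimes a'' \in X_{i+2}$ inside $N_{i+1}(A)$. In $\Lambda(A)$ it therefore commutes with their commutator $b(v',v'') \otimes a' \otimes a''$. Such commutators generate $Y_i$, and such elements $x$ generate $X_i$. Hence $K(A) = 1$ by Lemma \ref{lem:kernel}.
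\end{proof}

In the nonsingular case, by contrast, the amalgam is far from nilpotent.

\begin{Lemma}\label{lem:free}
If $b$ is nonsingular, the natural map $Y_1 * Y_2 \to \Lambda(R)$ is injective.
\end{Lemma}
\begin{proof}
Here $X_i = V$ and $Y_i = W$. The graph $\Gamma_i$ has no cycle of length $2$, since $X_{i+1} \cap X_{i+2}$ is trivial. A cycle of length $4$ would give a relation $x x' z z' = 1$ with $x,z \in X_{i+1}$ and $x',z' \in X_{i+2}$ all nontrivial. Abelianizing shows that $z = x^{-1}$ and $z' = x'^{-1}$. Then $b(x,x') = 0$, a contradiction. So $\Lambda(R)$ acts on a CAT(0) complex as in Section \ref{sec:triangles}.

Let $\sigma$ be the edge joining $o_1$ and $o_2$, and let $y \in Y_1$ be nontrivial. In the link $\Gamma_1$, the edges $\sigma$ and $y\sigma$ correspond to the vertices $X_3$ and $yX_3$, which are an even number of steps apart. If this number were at most $2$, we would have $y \in X_3X_2X_3$. Abelianizing shows that the middle factor would be trivial, giving $y \in X_3$, which is false. The distance between $\sigma$ and $y\sigma$ in the link is therefore at least $4\pi/3$. The same holds at $o_2$ for nontrivial $y \in Y_2$.

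Now let $y_1, \dotsc, y_n$, with $n \geq 1$, be nontrivial elements taken alternately from $Y_1$ and $Y_2$. By the previous paragraph the edges $\sigma,\ y_1\sigma,\ y_1y_2\sigma,\ \dotsc,\ y_1 \cdots y_n \sigma$ form a local geodesic. They are thus distinct, and $y_1 \cdots y_n \neq 1$.
\end{proof}

The next result says that this free product cannot be removed by adding finitely many relations to $\wh{G}(b)$. It is here that we need $Q$ to be smaller than $P^3$.

\begin{Proposition}\label{prop:aniso}
Suppose $R$ is infinite and $b$ is nonsingular. Then every finitely presented group which maps onto $G(b)$ contains a nonabelian free group. In particular, $G(b)$ is not finitely presented.
\end{Proposition}
\begin{proof}
For $n \geq 0$, let $K_n$ be the normal closure in $\wh{G}(b)$ of those commutators (\ref{eq:relator}) in which $a_1,a_2,a_3 \in A \cap t^{-n}R[[t]]$. By Lemma \ref{lem:kernel}, $K(A)$ is the increasing union of the $K_n$.

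Let $\phi: A \to R$ extract the coefficient of $t^{-n-1}$. It is $R$-linear and surjective, so $(\phi,\phi,\phi)$ induces a surjection $\Phi: \Lambda(A) \to \Lambda(R)$. We claim that $\Phi(K_n) = 1$. Conjugating a commutator (\ref{eq:relator}) by $(q_1,q_2,q_3) \in Q$ replaces each $a_j$ with $q_ja_j$. By the definition of $Q$ we have $\nu(q_j) \geq 0$ for some $j$. If $a_j \in t^{-n}R[[t]]$, it follows that $\phi(q_ja_j) = 0$, so $\Phi$ kills one of the two entries of the conjugated commutator. As $K_n$ is the normal closure in $\Lambda(A)$ of these conjugates, the claim follows.

Since $W$ is infinite, $\Lambda(R)$ contains a nonabelian free group by Lemma \ref{lem:free}. Free subgroups lift along surjections. Hence $\Lambda(A)/K_n$, and with it $\wh{G}(b)/K_n$, contains a nonabelian free group for every $n$.

Finally, let $H \to G(b)$ be a surjection with $H$ finitely presented. Since $G(b)$ is the direct limit of the groups $\wh{G}(b)/K_n$, this map lifts to $H \to \wh{G}(b)/K_n$ for some $n$. Since $\wh{G}(b)$ is finitely generated, the lift becomes surjective after increasing $n$. So $H$ contains a nonabelian free group. The last assertion follows because $G(b)$ is soluble.
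\end{proof}

We end the section by showing that (T) and (H) require only that $b$ be split over algebraically closed fields.

\begin{Proposition}\label{prop:homology}
The group $G(b) = N(A) \rtimes Q$ satisfies \textup{(T)}. It satisfies \textup{(H)} provided that, for every homomorphism from $R$ to an algebraically closed field $\kappa$, the base change $b_\kappa: V_\kappa \times V_\kappa \to W_\kappa$ is split.
\end{Proposition}
\begin{proof}
We write $N$, $\Lambda$, $K$ for $N(A)$, $\Lambda(A)$, $K(A)$. By Lemma \ref{lem:kernel}, $G(b)/[N,N]$ is the quotient of $\wh{G}(b)$ by the normal closure of the finitely generated $\bZ Q$-modules $Y_i$. It is finitely presented by Proposition \ref{prop:cover}, which gives (T).

For (H), we use the exact sequence of $\bZ Q$-modules
$$ H_2(\Lambda;\bZ) \to H_2(N;\bZ) \to K/[K,\Lambda]. $$
The first term is finitely generated by Proposition \ref{prop:cover}, so it suffices to show that the last term vanishes. In $\Lambda/[K,\Lambda]$ the commutators $[y,x]$ with $y \in Y_i$ and $x \in X_i$ are central, hence biadditive in $y$ and $x$. By Lemma \ref{lem:kernel} they generate $K/[K,\Lambda]$. The group $\Lambda/[K,\Lambda]$ has class at most three, so the Hall-Witt identity gives $\prod_i [[x_{i+1},x_{i+2}],x_i] = 1$. It follows that $K/[K,\Lambda]$ is a quotient of the cokernel of
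$$ J: X_1 \otimes_\bZ X_2 \otimes_\bZ X_3 \to \bigoplus_i Y_i \otimes_\bZ X_i, \qquad x_1 \otimes x_2 \otimes x_3 \mapsto \big( b(x_{i+1},x_{i+2}) \otimes x_i \big)_i. $$

This is a map of finitely generated modules over $A \otimes_\bZ A \otimes_\bZ A$. To see that it is surjective, it is enough to check this after base change along each triple of homomorphisms $\theta_1,\theta_2,\theta_3$ from $A$ to an algebraically closed field $\kappa$. The $i$th summand of the target becomes zero unless $\theta_{i+1}$ and $\theta_{i+2}$ agree on $R$. So if the three homomorphisms do not all agree on $R$, at most one summand survives. We are then done, since the values of $b$ span $W$ and hence each component of $J$ is surjective.

If they do all agree on $R$, the base change of $J$ is the map $V_\kappa^{\otimes 3} \to \bigoplus_i W_\kappa \otimes_\kappa V_\kappa$ given by the same formula. Suppose $b_\kappa(v,v') = b_\kappa(v'',v) = 0$, and place $v,v',v''$ in positions $i,i+1,i+2$. The image of this tensor is $b_\kappa(v',v'') \otimes v$ in the $i$th summand and zero in the others. Since $b_\kappa$ is split, such elements span the target.
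\end{proof}

\section{Main results}\label{sec:main}

It remains to find a bilinear map which is split or nonsingular according to whether a given scheme has a rational point. Throughout this section we work with the following data:
\begin{enumerate}
\item a ring $R_0$, either $\bZ$ or $\bF_p[s]$, with fraction field $k$,
\item a nonempty closed subscheme $Z \subset \bP^{d-1}_k$, $d \geq 2$, defined by quadrics, and
\item a finite subset $\cG \subset \GL_d(\bZ)$ which is closed under inversion and additively generates all $d \times d$ integer matrices.
\end{enumerate}
Any nonempty projective scheme can be brought into the form (2) by a computable Veronese embedding. For $\cG$ we may take the products of at most two elementary matrices $1 \pm E_{jl}$, $j \neq l$, including the empty product.

For each defining quadric, choose a bilinear form whose restriction to the diagonal is that quadric. Consider the $k$-span of these forms together with the minors $x_jy_l - x_ly_j$, and choose a basis of it with coefficients in $R_0$. This gives a bilinear map $\beta: R_0^d \times R_0^d \to R_0^e$ whose values span $k^e$ over $k$. For nonzero vectors $x,y$ over any extension of $k$ we have
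\begin{equation}\label{eq:beta}
\beta(x,y) = 0 \quad \Longleftrightarrow \quad [x] = [y] \in Z.
\end{equation}

Thus $\beta$ is nonsingular exactly when $Z(k) = \varnothing$. However, a single rational point provides too few zeros for $\beta$ to be split. We will first multiply the zeros by combining many twisted copies of $\beta$, and then shrink the target by a generic projection.

Set $c = 2d|\cG|^2$ and $I = \cG \times \cG \times \{1, \dotsc, c\}$. We write $\alpha^-$ and $\alpha^+$ for the first two coordinates of $\alpha \in I$. Let $V_0 = (R_0^d)^I$, a free module of rank $c^2/2$. For $\alpha,\gamma \in I$ and $x,y \in V_0$ we define
$$ \beta_{\alpha\gamma}(x,y) = \beta\big( (\gamma^-)^{-1}x_\alpha,\ (\alpha^+)^{-1}y_\gamma \big). $$
Given a family $f$ of vectors $f_{\alpha\gamma} \in R_0^{c^2}$, we then set
\begin{equation}\label{eq:b}
b(x,y) = \sum_{\alpha,\gamma \in I} \beta_{\alpha\gamma}(x,y) \otimes f_{\alpha\gamma} \ \in\ W_0 := R_0^e \otimes_{R_0} R_0^{c^2}.
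\end{equation}

\begin{Lemma}\label{lem:generic}
One can compute a family $f$ with the following properties.
\begin{enumerate}
\item For each choice of $\alpha^-,\alpha^+,\gamma^-,\gamma^+ \in \cG$, the $c^2$ vectors $f_{\alpha\gamma}$ with these labels form a basis of $k^{c^2}$.
\item If $x,y \in V_0 \otimes_{R_0} \ol{k}$ and $b(x,y) = 0$, then $\beta_{\alpha\gamma}(x,y) = 0$ for all $\alpha,\gamma$.
\end{enumerate}
\end{Lemma}
\begin{proof}
We work over $\ol{k}$, and let $F$ be the affine space of all families $f$. Property (1) holds on a dense open subset of $F$. Let $O \subset \bP(V_0) \times \bP(V_0)$ be the open set on which some $\beta_{\alpha\gamma}$ is nonzero. For fixed $(x,y) \in O$, the equation $b(x,y) = 0$ imposes at least one nontrivial linear relation on the vectors $f_{\alpha\gamma}$. It therefore defines a subspace of $F$ of codimension at least $c^2$. Since $\dim O \leq c^2 - 2$, the set of triples $(x,y,f) \in O \times F$ with $b(x,y) = 0$ has dimension less than $\dim F$. So (2) also holds on a dense open subset of $F$.

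As $R_0$ is infinite, $F(R_0)$ is Zariski dense, and some $f \in F(R_0)$ has both properties. For a given $f$, (1) is checked by computing determinants. By the Nullstellensatz, (2) is a radical membership problem in a polynomial ring over $k$, which is decided using Gr\"obner bases. We can thus find $f$ by enumerating $F(R_0)$.
\end{proof}

Fix such an $f$. Choose $h \in R_0 \smallsetminus \{0,-1\}$ divisible by the determinants of the bases in Lemma \ref{lem:generic}(1), and by a nonzero $e \times e$ minor of the linear map $R_0^d \otimes_{R_0} R_0^d \to R_0^e$ defined by $\beta$. Let $R \subset k$ be the admissible ring whose chosen elements are $h$ if $k = \bQ$, and $s,h$ if $k = \bF_p(s)$. It is a localization of $R_0$.

We now write $b: V \times V \to W$ for the base change of (\ref{eq:b}) to $R$. Over $R$ the values of $\beta$ span $R^e$, and the bases of Lemma \ref{lem:generic}(1) are bases of $R^{c^2}$. Evaluating $b$ on vectors with a single nonzero component shows that its values span $W$. We are thus in the setting of Section \ref{sec:bilinear}.

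\begin{Proposition}\label{prop:encode}
The map $b$ has the following properties.
\begin{enumerate}
\item If $Z(k) = \varnothing$, then $b$ is nonsingular.
\item Let $R'$ be an $R$-algebra. Suppose there is $z \in R'^d$ whose entries generate the unit ideal and which satisfies $\beta(z,z) = 0$. Then the base change of $b$ to $R'$ is split.
\end{enumerate}
\end{Proposition}
\begin{proof}
For (1), let $x,y \in V$ be nonzero and choose $\alpha,\gamma$ with $x_\alpha \neq 0$ and $y_\gamma \neq 0$. Then $\beta_{\alpha\gamma}(x,y) \neq 0$ by (\ref{eq:beta}), so $b(x,y) \neq 0$ by Lemma \ref{lem:generic}(2).

For (2) we work over $R'$. If the entries of a vector generate the unit ideal, then its translates under $\cG$ span $R'^d$. For $\alpha \in I$ and $g \in \cG$, let $z(\alpha,g)$ be the vector whose $\alpha$-component is $gz$ and whose other components vanish. These vectors span $V \otimes R'$, and
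\begin{equation}\label{eq:values}
b\big(z(\alpha,g),\, z(\gamma,g')\big) = \beta\big( (\gamma^-)^{-1}gz,\ (\alpha^+)^{-1}g'z \big) \otimes f_{\alpha\gamma}.
\end{equation}
In particular, the left side vanishes when $g = \gamma^-$ and $g' = \alpha^+$.

Fix $v = z(\alpha,g)$. For any $\gamma,\delta \in I$ with $\gamma^- = \delta^+ = g$, put $v' = z(\gamma,\alpha^+)$ and $v'' = z(\delta,\alpha^-)$. By (\ref{eq:values}) we have $b(v,v') = b(v'',v) = 0$, while
$$ b(v',v'') = \beta\big( (\delta^-)^{-1}\alpha^+z,\ (\gamma^+)^{-1}\alpha^-z \big) \otimes f_{\gamma\delta}. $$
Hold $\gamma^+$ and $\delta^-$ fixed and vary the last coordinates of $\gamma$ and $\delta$. The first tensor factor is then constant, and the second runs through a basis of $R'^{c^2}$. Next let $\gamma^+$ and $\delta^-$ range over $\cG$. The two arguments of $\beta$ then range independently over spanning sets of $R'^d$, so the first factors span $R'^e$. The vectors $b(v',v'')$ therefore span $W \otimes R'$, as required.
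\end{proof}

We can now assemble the proofs of the two theorems.

\begin{proof}[Proof of Theorem \ref{thm:main}]
We take $G_Z = G(b)$. If $Z(k) = \varnothing$, then assertion (3) follows from Propositions \ref{prop:encode}(1) and \ref{prop:aniso}. Otherwise, since $R_0$ is a principal ideal domain, a point of $Z(k)$ is represented by a vector $z \in R_0^d$ whose entries generate the unit ideal. Assertion (2) then follows from Proposition \ref{prop:encode}(2) with $R' = R$, together with Proposition \ref{prop:split}.

For (1), consider the closed subscheme of $\bP^{d-1}_R$ defined by $\beta(z,z) = 0$. Its image in $\mathrm{Spec}\, R$ is closed, and contains the generic point because $Z$ is nonempty. It therefore has a $\kappa$-point for every homomorphism from $R$ to an algebraically closed field $\kappa$. By Proposition \ref{prop:encode}(2) each $b_\kappa$ is split, so (T) and (H) hold by Proposition \ref{prop:homology}.

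It remains to write $G_Z$ as a matrix group. Let $L = k(t_1,t_2,t_3)$. Sending $t$ to $t_i$ gives three embeddings of $A$ in $L$. They induce embeddings $X_i \subset V \otimes L$ and $Y_i \subset W \otimes L$, where we use $t_i$ for $X_i$ and $t_{i+1},t_{i+2}$ for $Y_i$. Thus $N(A)$ is a subgroup of
$$ N_L := (V \otimes L)^3 \times (W \otimes L)^3, $$
with multiplication given by (\ref{eq:law}). Left translations of $N_L$ are affine maps of the underlying $L$-vector space. An element $(q_1,q_2,q_3) \in Q$ acts on $N_L$ by a diagonal automorphism, which scales the $i$th copy of $V \otimes L$ by $q_i(t_i)$ and the $i$th copy of $W \otimes L$ by $q_{i+1}(t_{i+1})\,q_{i+2}(t_{i+2})$.

This gives an affine action of $G_Z$ whose kernel is contained in $Q$. It is given by upper triangular matrices if we list the coordinates on $(W \otimes L)^3$ first, then those on $(V \otimes L)^3$, and last the homogenizing coordinate. We make it faithful by adding a diagonal block, in which the $j$th element of a basis of $Q$ scales the $j$th coordinate by $t_1$.

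The group $G_Z$ is generated by a basis of $Q$ together with the elements $v \otimes 1 \in X_i$, where $v$ runs through a basis of $V$. The matrices of these generators are read off from $b$ and $h$, which were computed from the equations of $Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:undec}]
Suppose such an algorithm exists, and let $Z$ be a projective scheme over $k = \bF_p(s)$. Using the Nullstellensatz we first decide whether $Z$ is empty. If it is not, we compute the matrices generating $G_Z$ and apply the algorithm to them. By Theorem \ref{thm:main} this decides whether $Z(k) \neq \varnothing$, contradicting Proposition \ref{prop:projective}.
\end{proof}

\begin{Remark}
The larger soluble linear group $G_Z^+ = N(A) \rtimes P^3$ is finitely presented for every $Z$. Indeed, the proof of Proposition \ref{prop:cover} applies with $P^3$ in place of $Q$. Moreover, $K(A)$ is the normal closure in $\Lambda(A) \rtimes P^3$ of the finitely many commutators $[w \otimes 1 \otimes 1, v \otimes 1]$ with $v$ and $w$ in fixed bases, since the three factors of $P^3$ act independently. Thus it is also undecidable whether the kernel of a homomorphism from a finitely presented soluble linear group onto $\bZ$ is finitely presented, even when this kernel is known to be finitely generated.
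\end{Remark}

\begin{Remark}
The failure of finite presentability need not be visible modulo any prime. Let $Z$ be the conic $x^2+y^2+z^2=0$ over $\bQ$, so that $G(b)$ is not finitely presented. For each prime $\ell$ not invertible in $R$, the conic has an $\bF_\ell$-point. By Propositions \ref{prop:encode} and \ref{prop:split}, the quotient of $G(b)$ obtained by replacing $R$ with $R/\ell R$ is finitely presented.
\end{Remark}

\end{document}
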